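\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Ann}{\mathrm{Ann}}

\begin{document}

\title[Multi-particle DLA at the percolation threshold]{Planar multi-particle DLA at the percolation threshold: scaling limit and speed exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the external multi-particle diffusion-limited aggregation (MDLA) process of \textsc{Nadtochiy}, \textsc{Shkolnikov} and \textsc{Zhang} on the triangular lattice. At particle density $1/2$ we identify its scaling limit. On the length scale $n$ and the time scale $n^{-3/4+o(1)}$, the aggregate converges to an Eden growth on the clusters of continuum percolation, with rates given by the conformally covariant pivotal measure. At densities $p$ slightly below $1/2$, we show that the aggregate grown from a large seed spreads linearly in all directions with high probability, at speed $(1/2-p)^{-7/3+o(1)}$. For such $p$, the diffusive scaling limit freezes the whole plane at once and does not solve the supercooled Stefan problem. The proof of linear growth rests on a renormalization lemma that requires no monotonicity.
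\end{abstract}

\maketitle

\section{Introduction and main results}

In the growth models of \textsc{Rosenstock} and \textsc{Marquardt} \cite{RM} and of \textsc{Witten} and \textsc{Sander} \cite{WS}, random walks stick to an aggregate when they reach it. The walks move simultaneously in the former (MDLA) and one at a time in the latter (DLA). Little has been proved about the large-scale geometry of either model on the plane. For DLA, see the radius bound of \cite{Ke1} and the recent work \cite{DJ}. For MDLA, linear growth is known at high density (\cite{SS}, \cite{Sly}) and is conjectured at every density.

In one space dimension much more is known. The growth exponents are found in \cite{KS}, \cite{Sly}, \cite{ENS}, and variants of MDLA converge to the supercooled Stefan problem (\cite{CS}, \cite{DT}). \textsc{Nadtochiy}, \textsc{Shkolnikov} and \textsc{Zhang} \cite{NSZ} asked for the scaling limit on the plane. They proved that diffusive limit points exist and satisfy the Stefan growth condition with an inequality, which is strict for certain specially arranged initial configurations. They did not identify the limit for independently placed particles.

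In the model of \cite{NSZ}, as in the simulations of \textsc{Voss} \cite{Vo}, an absorbed particle brings its whole cluster of particles with it. This singles out the percolation threshold. For independent walks on $\ZZ^2$, \textsc{Procaccia}, \textsc{Wang} and \textsc{Zhang} \cite{PWZ} recently showed that the process explodes in finite time at and above the threshold. They also showed that the radius grows linearly in an interval of densities below it. Herein, for the exclusion dynamics of \cite{NSZ}, we find the scaling limit at the threshold and the order of the speed near it.

\medskip

We use hexagonal cells in place of the squares of \cite{NSZ}, that is, we work on the triangular lattice with unit mesh. Let $D(r)$ be the closed disc of radius $r$ about the origin. The \emph{seed} consists of the sites in $D(r)$. Every other site initially holds a particle with probability $p\le1/2$, independently. Each edge with no endpoint in the aggregate exchanges the contents of its endpoints at rate $1$. A particle adjacent to the aggregate is absorbed at once, and this is repeated until no such particle remains. We write $A_t$ for the aggregate at time $t$.

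To describe the limit, recall that the open clusters of critical percolation converge to a countable family of compact sets, the $\mathrm{CLE}_6$ clusters (\cite{CN}, \cite{CCK}). For distinct clusters $U,U'$, let $\nu(U,U')$ be the mass of $U\cap U'$ under the pivotal measure of \textsc{Garban}, \textsc{Pete} and \textsc{Schramm} \cite{GPS1}; see \eqref{nu}. Given these objects, assign to the pairs $\{U,U'\}$ independent exponential weights of rates $\nu(U,U')$. Call a cluster \emph{reached by time $t$} if a finite chain of clusters of total weight at most $t$ joins it to a cluster meeting $D(1)$. Let $\Gamma_t$ be the closure of the union of $D(1)$ with all clusters reached by time $t$.

Since explosion is possible, we use the one-point compactification of the space of non-empty compact sets with the Hausdorff metric. Unbounded sets and exploded aggregates are identified with the point at infinity. Let $\alpha_4(n)$ be the critical probability of four alternating arms from a site to distance $n$, and put
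\[
s_n:=\frac1{n^2\alpha_4(n)}=n^{-3/4+o(1)}.
\]

\begin{theorem}\label{thm:limit}
There is a constant $\kappa\in(0,\infty)$ such that, for $p=1/2$ and $r=n\to\infty$, the finite-dimensional distributions of $(n^{-1}A_{s_nt})_{t\ge0}$ converge to those of $(\Gamma_{\kappa t})_{t\ge0}$.
\end{theorem}

The clusters are conformally invariant, and the rates $\nu$ are conformally covariant with exponent $3/4$ (\cite{CCK}, \cite{GPS1}). In particular, the law of the limit is rotationally invariant.

Below the threshold, let $L(p)$ be the correlation length and put
\[
\delta:=\tfrac12-p,\qquad v(p):=L(p)/\delta=\delta^{-7/3+o(1)}.
\]

\begin{theorem}\label{thm:speed}
There are $p_0<1/2$ and $c,C\in(0,\infty)$ such that the following hold for all $p\in(p_0,1/2)$ and $r\ge0$.
\begin{enumerate}[(a)]
\item Almost surely, $A_t\subset D(Cv(p)t)$ for all large $t$.
\item With positive probability, which tends to $1$ as $r\to\infty$,
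\[
\max_{x\in D(cv(p)t)}\dist(x,A_t)=o(t)\quad\text{as }t\to\infty.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $p\in(p_0,1/2)$ and $r=n\to\infty$. For every $t>0$, the functions $\dist(\,\cdot\,,n^{-1}A_{n^2t})$ converge to $0$ locally uniformly, in probability.
\end{corollary}

Thus, in the diffusive scaling of \cite{NSZ}, the plane freezes immediately. The frozen region receives mass $p$ per unit area, whereas the Stefan condition requires mass $1$.

\begin{rmk}
Our results concern densities near the threshold, and they use the absorption of whole clusters in an essential way. We do not prove linear growth at small densities, nor a limit shape at a fixed density, and we do not treat the square lattice.
\end{rmk}

The main difficulty is that MDLA is not monotone: the aggregate depletes its surroundings, and so closes connections that it would use later. Openings and closings occur at rates of the same order. We show that, near a recently formed part of the aggregate, a harmful closing requires additional arms and is therefore negligible. What remains is a first-passage percolation between clusters. Older parts of the aggregate are out of our control, and the renormalization is designed to avoid them.

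Several ideas are borrowed. The description of near-critical processes through marked pivotal points was proposed in \cite{CFN} and carried out in \cite{GPS1}, \cite{GPS2}. The proof of Lemma \ref{le:stab} follows the stability argument of \cite[Section 8]{GPS2}. Lemma \ref{le:AG} is an enhancement argument in the manner of \cite{AG}. The encircling of slow regions in Subsection \ref{ss:ren} is inspired by \cite{SS}. Near-critical first-passage percolation with weights $0$ and $1$ is studied in \cite{CCD}, \cite{Yao}.

\medskip

Section \ref{se:prel} constructs the process from static randomness and analyzes it locally. Section \ref{se:limit} proves Theorem \ref{thm:limit}. Section \ref{se:speed} proves Theorem \ref{thm:speed} and Corollary \ref{cor}.

\section{Preliminaries on percolation and on the MDLA process}\label{se:prel}

We write $|\cdot|$ for the sup-norm, $B(x,m)$ for its balls, and $\Ann_x(m,n)$ for $B(x,n)\setminus B(x,m)$. For a set $U$ of sites, $\partial U$ is the set of sites outside $U$ that are adjacent to $U$. The critical probabilities of one open arm, and of four alternating arms, across $\Ann_0(m,n)$ are $\alpha_1(m,n)$ and $\alpha_4(m,n)$.

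\subsection{Facts about percolation}
We use the Russo--Seymour--Welsh (RSW) estimates, Reimer's inequality \cite{Re}, and the following results.

\smallskip\noindent\textbf{(P1)} (\cite{Ke2}, \cite{No}, \cite{SW}.) Arm probabilities are quasi-multiplicative. Arms can be separated, and well-separated arms can be extended along prescribed corridors, at a bounded cost. The four-arm exponent is $5/4$, so that
\begin{equation}\label{poly}
m^2\alpha_4(m)\le C(m/n)^{1/2}\,n^2\alpha_4(n),\qquad m\le n.
\end{equation}
The half-plane three-arm exponent is $2$. The half-plane one-arm exponent is $1/3$; by conformal invariance, it is $4/9$ in a wedge of angle $3\pi/4$.

\smallskip\noindent\textbf{(P2)} (\cite{Ke2}, \cite{No}, \cite{SW}.) We have $\delta L(p)^2\alpha_4(L(p))\asymp1$ and $L(p)=\delta^{-4/3+o(1)}$. Up to any fixed multiple of $L(p)$, one-arm and four-arm probabilities at density $p$ are comparable to the critical ones. A rectangle of fixed shape and of size $ML(p)$ is crossed by an open path with probability at most $Ce^{-cM}$ at density $1/2-\delta$, and at least $1-Ce^{-cM}$ at density $1/2+\delta$.

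\smallskip\noindent\textbf{(P3)} (\cite[Section 4]{GPS1}, \cite{CCK}.) Rescale critical percolation by $1/n$. For a square $S$, let $\mu_n^S$ put mass $s_n$ on each site of $S$ with four alternating arms to the boundary of the concentric square $3S$. Jointly in law, these measures converge weakly to finite measures $\mu^S$, and the finitely many clusters of diameter larger than $\eps$ in any given box converge in the Hausdorff metric.

\smallskip\noindent\textbf{(P4)} (\cite[Section 3]{GPS1}; see also \cite[Section 5]{DGLZ}.) \emph{Faces at radius $m$} are four paths, alternately open and closed, which have their ends on the boundary of $B(0,m)$ and form a circuit around it. Condition critical percolation inside this circuit on four arms from $0$, one to each face. As $m\to\infty$, the law of the configuration in any fixed box converges, uniformly in the faces, to the four-arm incipient infinite cluster measure $\PP^\infty$.

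\smallskip
We also need a simple way of shortening paths.

\begin{lemma}\label{le:red}
Let $O$ be a set of sites and $\gamma$ a self-avoiding path. There is a path $\gamma'\subset\gamma\cup O$ with the same ends, such that the sites of $\gamma'\setminus O$ appear in the same order as on $\gamma$, and each of them is pivotal for connecting the ends within $O\cup\gamma'$.
\end{lemma}

\begin{proof}
From the first site, skip to the last site of $\gamma$ that is joined to it by a path with interior in $O$, and repeat. Two selected sites that are not consecutive cannot be joined in this way.
\end{proof}

We call $\gamma'$ the \emph{reduction of $\gamma$ with respect to $O$}. By planar duality, a site of $\gamma'\setminus O$ at distance more than $m$ from both ends has four alternating arms to distance $m$ in $O\cup\gamma'$.

\subsection{A static construction}
Examine the content of a site only when the site is adjacent to the aggregate. Let $I_t$ consist of $A_t$ and of the sites known to be empty at time $t$. Then $\partial A_t\subset I_t$. Given the history of $(A,I)$, the sites outside $I_t$ are occupied independently with probability $p$, because exchanges among them preserve this law. Hence $(A,I)$ can be constructed as follows.

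Let $\omega$ be site percolation of density $p$. Give each directed edge $e=(x,y)$ two independent Poisson clocks of rate $1$.
\begin{itemize}
\item When a site outside $I$ becomes adjacent to $A$, it joins $I$. If it is open in $\omega$, it also joins $A$. This happens at most once per site.
\item The \emph{absorbing clock} of $e$ runs while $x\in\partial A$ and $y\notin I$. When it rings, $y$ joins $I$, and $x$ joins $A$ if an independent Bernoulli$(p)$ variable equals $1$.
\item The \emph{moving clock} of $e$ runs while $x\in I\setminus(A\cup\partial A)$ and $y\notin I$. When it rings, $x$ leaves $I$ and $y$ joins $I$.
\end{itemize}
Let $\sigma_e$ be the running time until the first ring of the absorbing clock, and $\xi_e$ the Bernoulli variable of that ring. The words open, closed and cluster refer to $\omega$, unless we say otherwise.

Fix a \emph{horizon} $s>0$. A \emph{mark} is a clock whose first ring comes within running time $s$. Its endpoints are those of its edge $(x,y)$, and $x$ is its tail. Let $\omega^-$ be the set of open sites that are not endpoints of marks. In any region, as long as no clock there has run for longer than $s$:
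\begin{equation}\label{facts}
\begin{gathered}
\text{an absorbed site outside the seed is open or is the tail of a mark;}\\
\text{a cluster of $\omega^-$ is absorbed as soon as it is adjacent to $A$.}
\end{gathered}
\end{equation}
We write $T(P)$ for the absorption time of a connected subset $P$ of $\omega^-$.

\begin{definition}
Fix an integer $\rho\ge10$ and an edge $e=(x,y)$. The \emph{sides} of $e$ are the open clusters of $B(x,\rho)\setminus\{x,y\}$ that join $B(x,3)$ to the boundary of $B(x,\rho)$.

The edge $e$ is a \emph{door from $P$ to $Q$} if it has exactly two sides $P$ and $Q$, the site $x$ is closed and adjacent to both, and $y$ is not adjacent to $P$.

A mark on $e$ is \emph{regular} if $e$ has at most two sides, and $B(x,\rho+1)$ meets neither the seed nor the edge of any other mark.
\end{definition}

\begin{lemma}\label{le:local}
Let a regular mark on $e=(x,y)$ have two sides $P,Q$. The following hold within the horizon.
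\begin{enumerate}[(a)]
\item If $P$ and $Q$ are joined through open endpoints of $e$, then $T(P)=T(Q)$.
\item If $e$ is a door from $P$ to $Q$, the mark is its absorbing clock, and $\xi_e=1$, then $T(Q)\le T(P)+\sigma_e$.
\item Suppose that the aggregate passes from $P$ to $Q$ through endpoints of $e$, one of which is closed. Then the hypotheses of (b) hold, and $T(Q)=T(P)+\sigma_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{facts}, the aggregate can first enter $B(x,3)$ only by absorbing $P$ or $Q$. Until then $x,y\notin I$, which gives (a).

In (b), we may assume $T(P)<T(Q)$. The clock starts at time $T(P)$. No neighbor of $y$ can be absorbed before $x$ or $Q$ is. So the clock runs until it rings or $Q$ is absorbed.

In (c), the closed endpoint must be the tail $x$, absorbed at a ring of the absorbing clock. Just before this ring $y\notin I$, so $y$ is not adjacent to $P$. After the first ring, $y$ stays in $I\setminus A$. Hence this is the only ring, $\xi_e=1$, and $x$ is adjacent to both $P$ and $Q$.
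\end{proof}

\subsection{Marks with four arms}
Call a configuration \emph{admissible} if it agrees with $\omega$ away from the endpoints of marks. Let $\beta(m,n)$ be the probability that some admissible configuration has four alternating arms across $\Ann_0(m,n)$. In this subsection we only use that the marks are independent of each other and of $\omega$, that each has probability at most $s$, and that each edge has a bounded number of potential marks. We assume that
\begin{equation}\label{window}
n\le ML(p),\qquad s\,n^2\alpha_4(n)\le M,
\end{equation}
where $L(1/2)=\infty$. Constants may depend on $M$.

\begin{lemma}\label{le:stab}
Under \eqref{window}, $\beta(m,m')\le C\alpha_4(m,m')$ for $4\le m\le m'\le n$.
\end{lemma}

\begin{proof}
Write $b(k,l)=\beta(2^k,2^l)$ and $a(k,l)=\alpha_4(2^k,2^l)$. The bound is trivial if $l-k<10$. Otherwise, take an admissible configuration with four arms across $\Ann_0(2^k,2^l)$. Restore the states given by $\omega$ in $\Ann_0(2^{k+3},2^{l-3})$, one site at a time.

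If the four-arm event survives, then $\omega$ has four arms across the smaller annulus. If not, an endpoint $z$ of a mark, with $2^i\le|z|<2^{i+1}$ say, is pivotal for the event in an admissible configuration. Then $z$ has four arms to distance $2^{i-2}$, since otherwise the arm through $z$ could be rerouted. By independence and (P2),
\[
b(k,l)\le C_1a(k,l)+Cs\sum_{i=k+3}^{l-3}4^i\,b(k,i-1)\,b(2,i-2)\,b(i+2,l).
\]
We prove $b\le2C_1a$ by induction on $l$ and, for fixed $l$, on $l-k$. By quasi-multiplicativity and \eqref{poly}, the second term is at most $C'a(k,l)\,s\,4^l\alpha_4(2^l)$. So the induction works while $s\,4^l\alpha_4(2^l)$ is below a small constant. By \eqref{poly} and \eqref{window}, this covers all $2^l\le cn$. The remaining scales are bounded in number, and monotonicity of $\beta$ handles them.
\end{proof}

A mark is \emph{$m$-significant} if one of its endpoints has four alternating arms to distance $m$ in some admissible configuration.

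\begin{lemma}\label{le:marks}
Assume \eqref{window}, and consider the $(n/M)$-significant marks in a box of radius $Mn$.
\begin{enumerate}[(a)]
\item A given clock is such a mark with probability at most $Cn^{-2}$.
\item The probability that two of them are within distance $\eps n\ge1$ is at most $C\eps^{1/2}$.
\item With probability at least $1-C\alpha_1(4,\rho)-o(1)$ as $n\to\infty$, each of them is regular or has its box $B(x,\rho)$ inside the seed.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{le:stab}, the probability in (a) is at most $Cs\alpha_4(n)$.

The expected number of pairs at distance of order $m$ is at most
\[
Cn^2m^2s^2\alpha_4(m)^2\alpha_4(m,n)\le C(m/n)^{1/2}.
\]
Summing over dyadic $m$ gives (b).

For (c), only $O(\rho n)$ edges of the box are within distance $\rho+2$ of the boundary of the seed, and (a) disposes of them. The expected number of significant marks with a second mark meeting $B(x,\rho+1)$ is at most $C(\rho)s=o(1)$. Finally, three sides yield four alternating arms and a further disjoint open arm across $\Ann_x(4,\rho)$. By Reimer's inequality, the expected number of significant marks with three or more sides is at most
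\[
Cn^2s\,\alpha_4(4,\rho)\,\alpha_1(4,\rho)\,\beta(2\rho,n/2M)\le C\alpha_1(4,\rho).\qedhere
\]
\end{proof}

\section{The scaling limit at the critical density}\label{se:limit}

Throughout this section $p=1/2$. We first count the doors between large clusters, and then show that the aggregate grows only through them.

\subsection{Counting doors}
By the Skorokhod Representation Theorem, we may assume that the convergence in (P3) is almost sure. Fix $\eps>0$ and a tiling of the plane by squares $S$ of side $\eps/10$. For distinct continuum clusters $U,U'$ of diameter larger than $\eps$, set
\begin{equation}\label{nu}
\nu(U,U'):=\sum_S\mu^S(U\cap U').
\end{equation}
The first limit in the next proposition shows that this does not depend on $\eps$ or on the tiling. Let $U_n,U_n'$ be the discrete clusters converging to $U,U'$. Let $N_\rho(U_n,U_n')$ be the number of doors from a side in $U_n$ to a side in $U_n'$.

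\begin{proposition}\label{prop:doors}
There are constants $\lambda_\rho$, increasing to some $\lambda\in(0,6]$ as $\rho\to\infty$, such that in probability
\[
s_n\,\#(\partial U_n\cap\partial U_n')\to\nu(U,U'),\qquad s_nN_\rho(U_n,U_n')\to\lambda_\rho\,\nu(U,U').
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: contact points.} Every site of $\partial U_n\cap\partial U_n'$ is counted by $\mu_n:=\sum_S\mu_n^S$. Conversely, let $x$ be counted by $\mu_n$ and lie within $2an$ of both clusters, with $x\notin\partial U_n\cap\partial U_n'$. Then one of the two clusters contains neither open arm of $x$. It supplies a fifth disjoint arm across $\Ann_x(2an,\eps n/20)$. By Reimer's inequality, the expected mass of all sites with such a fifth arm in a bounded region is at most $C\alpha_1(2an,\eps n/20)$. This vanishes as $n\to\infty$ and then $a\downarrow0$.

Let $\psi$ be continuous and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In rescaled coordinates, integrate $\psi(\dist(\cdot,U_n)/a)\,\psi(\dist(\cdot,U_n')/a)$ against $\mu_n$. Letting $n\to\infty$ and then $a\downarrow0$ gives the first limit.

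\smallskip\noindent\textbf{Step 2: the constant.} We now drop the subscript $n$ from clusters and use lattice units. For $x\in\partial U\cap\partial U'$, let $f_x(U,U')$ count the doors from $U$ to $U'$ with tail $x$. Write
\[
f_x(U,U')=F_x+G_x(U,U'),\qquad F_x:=\tfrac12\big(f_x(U,U')+f_x(U',U)\big).
\]
Both clusters contain a side of every edge with tail $x$. So $2F_x$ is the total number of doors with tail $x$, counted with direction, and it depends only on $\omega$ in $B(x,\rho)$. The term $G_x$ changes sign when $U$ and $U'$ are exchanged.

Let $\lambda_\rho$ be the mean of $F_0$ under $\PP^\infty$, with the origin closed. Under $\PP^\infty$, the number of sides of an edge with tail $0$ is at least two and is non-increasing in $\rho$. It eventually equals two, by the extra-arm bound used in Lemma \ref{le:marks}(c). Hence a door remains a door as $\rho$ increases, and $\lambda_\rho\uparrow\lambda\le6$. By arm separation, with positive $\PP^\infty$-probability some neighbor $y$ of $0$ is closed together with all its neighbors. Then $(0,y)$ is a door for large $\rho$. Thus $\lambda>0$.

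It remains to prove, for each rescaled tile $S$, that
\begin{equation}\label{L2}
\EE\sum_{(U,U')}\Big(s_n\sum_{x\in S\cap\partial U\cap\partial U'}\big(f_x(U,U')-\lambda_\rho\big)\Big)^2\longrightarrow0.
\end{equation}
Here $(U,U')$ runs over the ordered pairs of distinct clusters reaching the boundary of $3S$. Expand the square as a sum over pairs of sites $x,x'$. The pairs with $|x-x'|<an$ contribute at most $Ca^{1/2}$, by the computation in Lemma \ref{le:marks}(b). So it suffices to show, for fixed small $a$ and uniformly in $|x-x'|\ge an$, that
\begin{equation}\label{pair}
\EE\sum_{(U,U')}\mathbf 1_{\{x,x'\in\partial U\cap\partial U'\}}\big[(F_x-\lambda_\rho)+G_x(U,U')\big]\big(f_{x'}(U,U')-\lambda_\rho\big)=o(\alpha_4(n)^2).
\end{equation}
The sum is bounded, and it vanishes outside the event $E$ that some indicator equals $1$. We have $\PP(E)\le C\alpha_4(n)^2$, where constants now depend on $a$.

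\smallskip\noindent\textbf{Step 3: the symmetric term.} The part of $E$ on which five disjoint arms cross $\Ann_x(\sqrt n,an/4)$ has probability $o(\alpha_4(n)^2)$. On the rest of $E$, exactly four interfaces cross this annulus and adjacent ones touch. Explored from outside, they delimit faces at radius $\sqrt n$ without revealing anything inside the faces.

Condition on the faces and on everything outside them. The indicator in \eqref{pair} is then a determined quantity times the indicator that $x$ is closed and has four arms to the faces. The factor at $x'$ is also determined. By (P4), the term $F_x-\lambda_\rho$ contributes $o(\alpha_4(n)^2)$.

\smallskip\noindent\textbf{Step 4: the antisymmetric term.} We show that the configuration near $x$ forgets which of its two arms belongs to $U$. Fix $m$, put $k_i=n^{i/(m+1)}$ for $1\le i\le m$, and condition on $\omega$ outside the annuli $\Ann_x(k_i,8k_i)$. These annuli leave $m+1$ gaps in $\Ann_x(\rho,an/4)$. Except on a part of $E$ of probability $o(\alpha_4(n)^2)$, each gap is crossed by exactly two of its own open clusters. We call these \emph{channels}.

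An open path that crosses a gap must use one of its channels. Consequently, $E$ occurs if and only if a determined condition holds and, for each $i$, the $i$-th annulus joins the two channels inside it bijectively to the two channels outside it. Here connections are taken within the annulus and its two neighboring gaps. Let $q_i,q_i'$ be the conditional probabilities of the two bijections. The annuli are conditionally independent. Changing one bijection reverses the sign of $G_x$ and leaves the factor at $x'$ unchanged. So the conditional contribution of $G_x$ is at most
\[
C\prod_{i=1}^m\frac{|q_i-q_i'|}{q_i+q_i'}
\]
times the conditional probability of $E$.

We claim that $q_i+q_i'\ge\theta$ implies $q_i,q_i'\ge c(\theta)>0$. Explore the interfaces of $\Ann_x(k_i,2k_i)$ from inside, and those of $\Ann_x(4k_i,8k_i)$ from outside. By the half-plane three-arm bound, with probability at least $1-\theta/2$ the ends of the crossing interfaces at radii $2k_i$ and $4k_i$ are at mutual distances at least $c'(\theta)k_i$. So, with conditional probability at least $\theta/2$, this holds and the two channels on each side extend to these radii as distinct clusters. By (P1), the two open arms and the two closed arms between them can then be joined across $\Ann_x(2k_i,4k_i)$ along prescribed corridors, with probability bounded below. Adding a half turn to the corridors changes the bijection. This proves the claim.

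Finally, by quasi-multiplicativity,
\[
\PP(E,\ q_i+q_i'<\theta)\le\theta\,\alpha_4(k_i)\,\alpha_4(8k_i,an/4)\,\alpha_4(an/4)\le C\theta\alpha_4(n)^2.
\]
Apply Markov's inequality to the number of such indices $i$. The contribution of $G_x$ to \eqref{pair} is then at most $C\big(\theta+(1-c(\theta))^{m/2}+o(1)\big)\alpha_4(n)^2$. Let $n\to\infty$, then $m\to\infty$, and then $\theta\downarrow0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
Fix $t_0>0$, a large $R$ and a small $\eps_0>0$, and use the horizon $s=t_0s_n$. Then \eqref{window} holds.

Call a cluster \emph{large} if it meets $B(0,Rn)$ and has diameter larger than $\eps n$. A cluster \emph{touches} the seed if it meets it or is adjacent to it. For $t\le t_0$, consider the chains of large clusters that begin with one touching the seed and proceed through doors $e$ with $\xi_e=1$ and $\sum\sigma_e\le s_nt$. Let $H_t$ be the union of the seed with all clusters on such chains.

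\smallskip\noindent\textbf{Step 1: a good event.} Call a mark \emph{relevant} if, in some admissible configuration, one of its endpoints $z$ outside the seed is pivotal for connecting the seed to a site at distance at least $\eps_0n$ from $z$. We first exclude relevant marks close to the seed.

Let $z$ be at distance $un$ from the seed, with $u\le\eps_0/100$. If $z$ is pivotal as above, it has four admissible arms to distance $un/2$. This event does not involve $\omega$ inside the seed. By the wedge exponent in (P1), the seed contains an open crossing of $\Ann_z(4un,\eps_0n/4)$ with probability at least $cu^{1/2}$, independently. The arm that leaves $z$ away from the seed is not connected to this crossing within the annulus. So the annulus is then crossed by four admissible arms. By Lemma \ref{le:stab}, a mark at $z$ is present and relevant with probability at most $Cs\,u^{-1/2}\alpha_4(n)$. Summing over $z$, the probability of a relevant mark within $\eps_1n$ of the seed is at most $C\eps_1^{1/2}$.

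Choose $R'$ so that, with high probability, all clusters meeting $B(0,Rn)$ lie in $B(0,R'n)$. Then choose $\eps_1\ll\eps_0$, $\eps\ll\eps_1$ and $\rho$, in this order. By the above and Lemma \ref{le:marks}, the following hold in $B(0,R'n)$ with probability as close to $1$ as we wish, for large $n$:
\begin{enumerate}[(i)]
\item relevant marks are at distance at least $\eps_1n$ from the seed, and hence are $(\eps_1n/2)$-significant;
\item relevant marks are at mutual distances at least $3\eps n$;
\item every $(\eps n/4)$-significant mark is regular or has its $\rho$-box inside the seed.
\end{enumerate}
We work on this event.

\smallskip\noindent\textbf{Step 2: if $H_t\subset B(0,(R-1)n)$, then $A_{s_nt}$ lies within $3\eps_0n$ of $H_t$.} Let $O$ be the union of $\omega^-$ and the seed, and contract each cluster of $O$ to a vertex. Order the absorptions so that the clusters of $O$ adjacent to an absorbed site come immediately after it, unless they came earlier. Define the parent of a vertex as its earliest absorbed neighbor.

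Ancestral lines have the pivotality property of Lemma \ref{le:red}. Indeed, suppose that a vertex of a line could be joined to a later vertex $w$ through $O$ alone, skipping a site $w'\notin O$ of the line. Then $w$ would have a neighbor absorbed before $w'$, contrary to the choice of its parent.

Suppose that $z$ is the first absorbed site at distance more than $3\eps_0n$ from $H_t$, and that it is absorbed by time $s_nt$. Follow its ancestral line from the seed until it comes within $\eps_0n$ of $z$. All marks on this stretch are relevant, hence regular. By (i) and (ii), the clusters visited until the line comes within $2\eps_0n$ of $z$ are large. By Lemma \ref{le:local}(c), each passage between two different ones uses a door with $\xi_e=1$ and takes time $\sigma_e$. So these clusters lie in $H_t$, a contradiction.

\smallskip\noindent\textbf{Step 3: $H_t$ lies within $3\eps_0n$ of $A_{s_nt}$, unless the process has exploded.} Let $z\in U_m$, where $U_0,\dots,U_m$ is a chain as in the definition of $H_t$. We may assume that its clusters are distinct and that only $U_0$ touches the seed. Let $e_i=(x_i,y_i)$ be the door from $P_i\subset U_{i-1}$ to $Q_i\subset U_i$. Its mark is regular by (iii).

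Moving $z$ slightly if needed, take a path from the seed to $z$ through $U_0,x_1,U_1,\dots,U_m$. It can be chosen to avoid every $y_i$, because $Q_i$ is the only side that can be adjacent to $y_i$. Reduce this path with respect to $O$, and follow it until it comes within $\eps_0n$ of $z$. All marks on this stretch are relevant, hence regular. Those crossed through open sites cause no delay, by Lemma \ref{le:local}(a).

If $x_i$ is retained, the part of the path before it lies in clusters that touch the seed or are adjacent to some $x_j$ with $j<i$. None of these is $U_i$. So $x_i$ is crossed from $P_i$ to $Q_i$, with a delay of at most $\sigma_{e_i}$ by Lemma \ref{le:local}(b). The total delay is at most $s_nt$.

\smallskip\noindent\textbf{Step 4: passage to the limit.} By Steps 2 and 3, either both $n^{-1}A_{s_nt}$ and $n^{-1}H_t$ leave $B(0,R-2)$, or their Hausdorff distance is at most $3\eps_0$. They are therefore close in the compactified space.

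By (P3), the large clusters converge. By scale invariance, almost surely no continuum cluster has diameter exactly $\eps$, or meets $D(1)$ or $B(0,R)$ only in its boundary. By Proposition \ref{prop:doors}, the minimum of $\sigma_e/s_n$ over the doors from $U$ to $U'$ with $\xi_e=1$ converges to an exponential variable of rate $\lambda_\rho\nu(U,U')/2$. An edge is a door for at most one unordered pair of clusters. For each pair, only the doors from the cluster that is reached first matter. Hence $(n^{-1}H_t)$ converges in finite-dimensional distributions to $(\Gamma^{\eps,R}_{\lambda_\rho t/2})$, where $\Gamma^{\eps,R}$ is defined like $\Gamma$ but uses only the large clusters.

Let $\rho\to\infty$, then $\eps\downarrow0$, and then $\eps_0\downarrow0$ and $R\to\infty$. The sets $\Gamma^{\eps,R}_t$ increase, and their union is dense in $\Gamma_t$. So they converge to $\Gamma_t$ in the compactified space. This proves the theorem with $\kappa=\lambda/2$.\qed

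\begin{rmk}
The limit does not explode at time $0$. For $t_0\le1$, the estimates of Step 1 and Lemma \ref{le:marks}(a) bound the expected number of relevant marks in $B(0,Rn)$ by $C(R,\eps_0)\,t_0$. Hence $\Gamma_t$ is bounded with probability tending to $1$ as $t\downarrow0$.
\end{rmk}

\section{Speed of growth and the supercooled Stefan problem}\label{se:speed}

Throughout this section, $\delta>0$ is small and $L=L(p)$.

\subsection{Proof of Theorem \ref{thm:speed}(a)}
Call $x$ \emph{fast} if it is open or if $\min_y\sigma_{(x,y)}\le\delta/12$. Sites are fast independently, with probability at most $1/2-\delta/2$. By (P2) and \eqref{poly}, the correlation length at that density is $O(L)$. Hence, for a large constant $M$, a fast path crosses a given annulus of radii $ML$ and $2ML$ with very small probability.

A Peierls argument now shows that, almost surely for all large $n$, every path from the seed to distance $n$ contains at least $cn/L$ sites that are not fast. Such a site is absorbed more than $\delta/12$ after its first neighbor. Follow the earliest absorbed neighbors back to the seed. We see that reaching distance $n$ takes time at least $c'\delta n/L$.\qed

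\subsection{Spreading of a young aggregate}
Call $x$ a \emph{gate} if, for some edge $e=(x,y)$, the site $y$ and all its neighbors are closed, $\xi_e=1$, and $\sigma_e\le C_0\delta$. If such an edge has exactly two sides, both adjacent to $x$, then it is a door in both directions.

\begin{lemma}\label{le:AG}
There is an absolute constant $C_0$ with the following property. In a rectangle, declare each site within distance $20$ of the boundary to be \emph{sprinkled} with probability $4\delta$, independently. Then a left-right crossing by open sites, sprinkled sites and gates is at least as likely as an open crossing at density $1/2+\delta$.
\end{lemma}

\begin{proof}
Sprinkle the remaining sites with probability $u$. In the definition of a gate, replace the condition on $(\xi_e,\sigma_e)$ by the condition that $e$ is \emph{active}, which happens independently with probability $g$. Let $\Theta(u,g)$ be the crossing probability. We show that $\partial_u\Theta\le C_2\,\partial_g\Theta$ for small $u,g$. Then $\Theta(0,4C_2\delta)\ge\Theta(4\delta,0)$, and it remains to choose $C_0$ so that $p(1-e^{-C_0\delta})\ge4C_2\delta$.

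Suppose that the sprinkling of $x$ is pivotal. By Russo's formula, it suffices to make an edge near $x$ pivotal at a bounded cost in probability. Consider the active edges whose tails are linked to $x$ by a chain of such tails with steps of graph distance at most $10$. Deactivate them all, and open those tails that were gates. The set of usable sites does not change. There are at most $C^k$ possibilities involving $k$ such edges, so the cost is at most $\sum_k(Cg)^k\le2$. We may thus assume that no active edge has its tail within graph distance $10$ of $x$.

Let $S_j$ be the hexagon of sites at graph distance $j$ from $x$. Take a shortest crossing when $x$ is usable. Let $a,b$ be its first and last sites on $S_3$; they are distinct and not adjacent. Open $a$ and $b$, and make all other sites within graph distance $3$ of $x$ closed and unsprinkled. There is now no crossing, but any connection from $a$ to $b$ creates one.

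If $a$ and $b$ have a common neighbor $x'\in S_2$, then an edge from $x'$ to $S_1$ is pivotal. Otherwise, removing their neighbors from $S_2$ leaves an arc of at least four sites, which contains a corner $w$ of $S_2$. Open this arc, except for $w$, together with the two sites of $S_2$ that flank it. This gives two non-adjacent open paths, one from $a$ and one from $b$. Both are adjacent to the corner $w'$ of $S_1$ next to $w$. The edge $(w',x)$ is then pivotal.
\end{proof}

Put $K=100$. Given a length $\ell$ and a time $\tau$, define for $z\in\ZZ^2$
\[
h(z):=\tau^{-1}\inf\{t:\ I_t\cap B(\ell z,\ell/2)\neq\emptyset\}.
\]
Call $z$ \emph{$J$-exposed} if $h(z)<\infty$ and $h(z')\ge h(z)-J|z'-z|$ for all $z'\in\ZZ^2$. When an exposed block is first reached, the aggregate has not been near it for long.

\begin{proposition}\label{prop:block}
For every $q>0$ there are constants $M,N$ such that the following holds with $\ell=ML$ and $\tau=NC_0\delta$, for all small $\delta$ and all $r\ge10\ell$. There are events $\{z\text{ is good}\}$, of probability at least $1-q$ and determined by the static randomness in $B(\ell z,11\ell)$, such that
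\begin{equation}\label{H2}
z\text{ good and $2K$-exposed}\ \Longrightarrow\ h(z')\le h(z)+1\ \text{ whenever }|z'-z|\le1.
\end{equation}
\end{proposition}

\begin{proof}
Center the coordinates at $\ell z$. Consider the rectangles $[-6\ell,6\ell]\times[(j-\frac14)\ell,(j+\frac14)\ell]$ with $|j|\le3$, and their seven vertical counterparts. By (P2) and Lemma \ref{le:AG}, we can choose $M$ so that the following holds with probability at least $1-q/3$. Each rectangle is crossed lengthwise by open sites, sprinkled sites and gates, and all clusters meeting $B(0,8\ell)$ have diameter at most $\ell/100$.

Reduce each crossing with respect to $\omega$, and keep a piece running from $-5\ell$ to $5\ell$. Use a horizon of order $\delta$ that does not depend on $N$, and regard sprinkled sites as additional marks. Condition \eqref{window} holds with $n=\ell$, by (P2). Every closed site on the pieces belongs to an $(\ell/2)$-significant mark. By Lemma \ref{le:marks}(a), the expected number of gates on the pieces is bounded in terms of $M$. The expected number of sprinkled closed sites on them is $O(1/\ell)$, as only $O(\ell)$ sites can be sprinkled. Choose $N$ so that, except with probability $q/3$, the pieces consist of open sites and at most $N$ gates in total.

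Now take the horizon $s=(20K+1)\tau$, for which \eqref{window} holds with a larger constant. Reduce the pieces with respect to $\omega^-$, and keep pieces running from $-4\ell$ to $4\ell$. Call their union the \emph{grid}. It is connected, meets the blocks of all $z'$ with $|z'-z|\le1$, and contains a circuit around $B(0,2\ell)$. All marks on it are $(\ell/2)$-significant. Choose $\rho$ large and then $\delta$ small. By Lemma \ref{le:marks}(c), except with probability $q/3$, all these marks are regular or deep inside the seed, and no connected set of marked edges in $B(0,10\ell)$ has diameter $\ell/2$. Call $z$ good if all the above events occur.

Let $z$ be good and $2K$-exposed. No site of $B(0,10\ell)$ belongs to $I$ before time $(h(z)-20K)\tau$. So the clocks there stay within the horizon until time $(h(z)+1)\tau$. At time $h(z)\tau$, the block of $z$ contains a site of $I$, which is linked by marked edges to $A\cup\partial A$. Thus $A$ meets $B(0,2\ell)$. Being connected and containing the seed, it also meets the grid. If it does so at an endpoint of a regular mark, then it contains a side of that mark. In every case it contains a site of $\omega^-$ on the grid.

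From there, \eqref{facts} and Lemma \ref{le:local}(a),(b) carry the aggregate along the grid. Each gate causes a delay of at most $C_0\delta$, and there are no other delays. Hence all sites of $\omega^-$ on the grid are absorbed within a further time $\tau$.
\end{proof}

\subsection{Renormalization without monotonicity}\label{ss:ren}
Besides \eqref{H2}, we use only one property of $h$. The set of sites that have belonged to $I$ by a given time is connected and contains the seed. Therefore, with sup-norm adjacency on $\ZZ^2$,
\begin{equation}\label{H1}
\text{each set $\{h\le u\}$, $u\ge0$, is connected and contains the blocks of the seed.}
\end{equation}

Set $b_0=1$, $R_0=11$, $e_0=0$, $c_0=1$, $K_0=2K$ and, for $k\ge1$,
\begin{gather*}
D_k=4R_{k-1},\qquad b_k=2^{k+6}KD_k,\qquad R_k=2^{2k+5}b_k,\\
e_k=12KD_k,\qquad c_k=c_{k-1}+2e_{k-1}/b_{k-1},\qquad K_k=K(1+2^{-k}).
\end{gather*}
Then $e_k\le2^{-k-2}b_k$, $c_k\le2$ and $\log R_k=O(k^2)$.

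A point is \emph{$0$-bad} if it is not good. It is \emph{$k$-bad} if, within distance $R_k$ of it, there are two $(k-1)$-bad points more than $D_k$ apart. This event is determined within $2R_k$ blocks. So its maximal probability $q_k$ satisfies $q_k\le(2R_k+1)^4q_{k-1}^2$. We fix $q$ in Proposition \ref{prop:block} so small that $q_k\le\exp(-2^k)$ for all $k$.

Let $k_r$ be the first $k\ge1$ with $b_k\ge r/(4\ell)$. Let $E_r$ be the event that, for all $k\ge k_r$, no $(k-1)$-bad point lies within $R_k$ of the origin. Then $\PP(E_r)\to1$ as $r\to\infty$.

For $J>0$, define the $J$-Lipschitz function
\[
h_J(y):=\min_{m\in\ZZ^2}\big(h(m)+J|m-y|\big).
\]
A minimizer $m$ for $y$ is $J$-exposed. It is also a minimizer for each point of a geodesic from $m$ to $y$. Write $f=h_{2K}$.

\begin{lemma}\label{le:ren}
On $E_r$, if $z$ is $K_k$-exposed and not $k$-bad, then
\[
f(y)\le h(z)+c_k|y-z|+e_k\qquad\text{whenever }|y-z|\le b_k.
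\]
\end{lemma}

\begin{proof}
For $k=0$ this is \eqref{H2}. Assume the statement at level $k-1$. Write $g=h_{K_{k-1}}\le f$, $b=b_{k-1}$, $e=e_{k-1}$ and $D=D_k$. Let $m(y)$ be a minimizer for $g(y)$. In this proof, bad means $(k-1)$-bad.

\smallskip\noindent\textbf{Step 1: localization.} Since $z$ is $K_k$-exposed, $m=m(y)$ satisfies
\[
h(z)-K_k|m-z|+K_{k-1}|m-y|\le g(y)\le h(z)+K_{k-1}|y-z|.
\]
Consequently,
\begin{equation}\label{loc}
|m(y)-z|\le2^{k+2}|y-z|.
\end{equation}

\smallskip\noindent\textbf{Step 2: minimizers that are not bad.} Suppose that $m=m(y)$ is not bad. Let $y'$ be the point of a geodesic from $m$ to $y$ at distance $d=\min(b,|m-y|)$ from $m$. The induction hypothesis gives
\[
h(m)+Kd\le g(y')\le f(y')\le h(m)+2d+e.
\]
Hence $d\le e<b$, and so $|m-y|\le e$. A second application of the hypothesis gives
\[
f(y'')\le g(y)+c_{k-1}|y''-y|+e\qquad\text{for }|y''-y|\le\lceil b/2\rceil.
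\]
Iterate this along a path of length $n\ge1$ from $y_0$ to $y_1$. If the minimizers of all points before $y_1$ are not bad, we obtain
\begin{equation}\label{walk}
g(y_1)\le f(y_1)\le g(y_0)+c_kn+e.
\end{equation}
By \eqref{loc}, this proves the lemma if there is no bad point within $2^{k+2}b_k$ of $z$.

\smallskip\noindent\textbf{Step 3: encircling the bad points.} Otherwise, let $w$ be such a bad point. All bad points of $B(z,R_k)$ lie in $B(w,D)$. Let $\Sigma=\{y:|y-w|=2D\}$, a circuit of length $16D$. By \eqref{loc}, the minimizers of all points of $\Sigma\cup B(z,b_k)$ lie in $B(z,R_k)$.

Let $u=\min_{B(w,D)}h$. We may assume $u<\infty$, since otherwise no minimizer lies in $B(w,D)$. The seed is not enclosed by $\Sigma$: it is too large if $k<k_r$, and $|w|>R_k$ on $E_r$ if $k\ge k_r$. By \eqref{H1}, some $y_0\in\Sigma$ has $g(y_0)\le h(y_0)\le u$.

If $y\in\Sigma$ has a minimizer in $B(w,D)$, then $g(y)\ge u+KD$. Walk around $\Sigma$ from $y_0$. At the first such point, \eqref{walk} would give $g\le u+32D+e<u+KD$. Hence there is no such point. Points outside $\Sigma$ have no minimizer in $B(w,D)$ either, because a geodesic to it would cross $\Sigma$.

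Finally, follow a geodesic from $z$ to $y$. Apply \eqref{walk} before its first visit to $B(w,2D)$ and after its last one. In between, use that $f$ is $2K$-Lipschitz. This gives
\[
f(y)\le h(z)+c_k|y-z|+2e+2K(4D+2)\le h(z)+c_k|y-z|+e_k.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem \ref{thm:speed}(b) and Corollary \ref{cor}}
The origin is $J$-exposed for every $J$, as $h(0)=0$. Work on $E_r$, and let $b_{k-1}<|y|\le b_k$ with $k\ge k_r$. There is no $(k-1)$-bad point in $B(0,R_k)$. So Step 2 of the last proof, with $z=0$, yields a point $m$ with
\[
|m-y|\le e_{k-1}\le2^{-k-1}|y|,\qquad h(m)\le3|y|.
\]
Thus, by time $3\tau|y|$, the set $I$ has come within $o(\ell|y|)$ of $\ell y$. This holds uniformly in $r$, as $|y|\to\infty$ with $|y|\ge r/(4\ell)$.

It remains to replace $I$ by $A$. In the original particle system, each site of $I\setminus A$ carries a hole that was once adjacent to $A$ and has performed a simple random walk since it last was. By the proof of part (a), the number of holes involved up to time $t$ is polynomial in $t+r$. Random walk tail bounds and the Borel--Cantelli Lemma then show that, almost surely for large $t$, every site that has belonged to $I$ by time $t$ is within $t^{2/3}$ of $A_t$. Since $\ell/\tau$ is a constant multiple of $L/\delta$, the conclusion of (b) holds almost surely on $E_r$.

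For a smaller seed, all other sites of a large disc are initially occupied with positive probability. On that event, the process coincides with the one started from the large disc. This completes the proof of Theorem \ref{thm:speed}.

For the corollary, take $r=n$ and fix $R$. The same estimates show that, with probability tending to $1$, every point of $D(Rn)$ is within $o(n)$ of the aggregate by time $C(R,p)\,n$. This time is smaller than $n^2t$ for large $n$.\qed

\end{document}
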